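\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumitem}

\newtheorem{thm}{Theorem}
\newtheorem{defin}{Definition}
\newtheorem{lemma}{Lemma}[section]
\newcommand{\pr}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Lmax}{L_{\max}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cG}{\mathcal{G}}

\title{The exact circumference and path cover number\\ of sparse random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G\sim G(n,c/n)$, where $c>1$ is any constant, and let $\ell\to\infty$ slowly. We prove that with high probability the length of a longest cycle in $G$ is exactly the largest number of vertices that can be covered by disjoint cycles of length greater than $\ell$, and that a longest cycle can be found and certified in polynomial time. We also determine the path cover number exactly, and find an optimal Hamilton completion in polynomial time, for every $c>0$. Earlier results of this precision required $c\ge 20$.
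\end{abstract}

\section{Introduction}\label{sec:intro}

The binomial random graph $G(n,p)$ becomes Hamiltonian when $np$ passes $\log n+\log\log n$, as shown by Koml\'os and Szemer\'edi \cite{KS83} and by Bollob\'as \cite{B84}. When $p=c/n$ for a constant $c$, the graph is far from Hamiltonian, and there are two standard ways to say how far. One is the \emph{circumference} $\Lmax(G)$, the length of a longest cycle. The other is the least number $\mu(G)$ of edges whose addition makes $G$ Hamiltonian. For a non-Hamiltonian graph this is the \emph{path cover number}, the least number of disjoint paths covering all vertices. Both parameters are NP-hard to compute.

Ajtai, Koml\'os and Szemer\'edi \cite{AKS} proved that the circumference is typically linear in $n$ for every $c>1$. The precise results concern large $c$. Frieze \cite{F86} showed that a longest cycle misses $(1+o_c(1))ce^{-c}n$ vertices, and Alon and Krivelevich \cite{AK} showed that $\mu(G)=(1+o_c(1))\frac12ce^{-c}n$. Anastos and Frieze \cite{AF} proved that $\Lmax(G)/n$ converges when $c$ is large, and Anastos \cite{An} extended this to $c\ge20$. Anastos, Erde, Kang and Pfenninger \cite{AEKP} added a central limit theorem for large $c$. For $np\ge 20$, Alon and Anastos \cite{AA} identified $\mu(G)$ exactly and gave a polynomial time algorithm for an optimal completion.

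These proofs route a cycle through a robustly Hamiltonian subgraph, such as the strong $4$-core of \cite{An}. No such subgraph is available for small $c$, where even the $3$-core is empty. In this paper we determine both parameters exactly for all densities, by showing that each coincides with the value of a matching problem.

\begin{defin}
A \emph{packing} in $G$ is a union $M$ of vertex disjoint cycles, and $|M|$ is its number of edges. Let $R(G)$ be the maximum size of a packing, and $R_\ell(G)$ the maximum size of a packing with no cycle of length at most $\ell$. Let $\nu_\ell(G)$ be the maximum number of edges in a subgraph with maximum degree at most $2$ and no cycle of length at most $\ell$.
\end{defin}

The number $R(G)$ is found by one weighted matching computation. The same is true of $R_\ell(G)$ and $\nu_\ell(G)$ after guessing an unused edge on each short cycle, and a sparse random graph has very few short cycles. Our main result is the following.

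\begin{thm}\label{main}
Let $c>1$ be fixed, let $G\sim G(n,c/n)$, and let $\ell=\ell(n)\to\infty$ with $\ell=o(n)$.
\begin{enumerate}[label=(\roman*)]
\item With high probability $\Lmax(G)=R_\ell(G)$.
\item The difference $R(G)-\Lmax(G)$ is bounded in probability.
\item There is a randomized polynomial time algorithm that either returns a longest cycle of its input or reports failure, and that succeeds on $G$ with high probability.
\end{enumerate}
\end{thm}

\begin{thm}\label{cover}
Let $c>0$ be fixed, let $G\sim G(n,c/n)$, and let $\ell=\ell(n)\to\infty$. Then with high probability $\mu(G)=n-\nu_\ell(G)$, and a minimum path cover of $G$ is found by a deterministic polynomial time algorithm.
\end{thm}

Neither equality holds with high probability for bounded $\ell$, since $G$ has an isolated cycle of length $\ell+1$ with probability bounded away from zero. An early step of the proof, property (P7) below, also shows that $\Lmax(G)/n$ converges for every $c>1$. Most of the work goes into passing from an error of $o(n)$ to no error at all.

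Several ideas come from earlier work. The tree recursion of Section \ref{sec:tree} is the cavity equation that Marinari and Semerjian \cite{MS} used heuristically, and we treat it by the objective method \cite{AS}. Lemma \ref{lem:atom} is inspired by Ushiki's theorem \cite{U} on the absence of saddle connections for entire maps. The second moment computation for random matchings is in the tradition of Robinson and Wormald \cite{RW} and Kim and Wormald \cite{KW}. Sampling $2$-regular subgraphs until a connected one appears was analysed for random regular graphs in \cite{FJMRW}, and related heuristics were tested in \cite{MSV}.

Section \ref{sec:prelim} contains notation and auxiliary results. Theorem \ref{main} is proved in Section \ref{sec:proof}, and the much easier Theorem \ref{cover} in Section \ref{sec:cover}.

\section{Preliminaries}\label{sec:prelim}

We identify subgraphs with their edge sets and omit rounding signs. The \emph{core} of a graph is its $2$-core, and a \emph{branch vertex} is a vertex of degree at least $3$ in the core. Deleting an edge destroys at most two branch vertices. We write $\theta\in(0,1)$ for the solution of $\theta=1-e^{-c\theta}$, and recall that $ce^{-c\theta}<1$.

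We use Tutte's reduction to perfect matchings. For every vertex $v$ of a graph $G$, the graph $\Gamma(G)$ has two \emph{slots} $v_1,v_2$ and a node $(v,e)$ for each edge $e$ at $v$. These nodes form the \emph{gadget} of $v$. The edge $v_1v_2$ has cost $1$. The edges $v_i(v,e)$, and the \emph{middle edges} $(u,e)(v,e)$ for $e=uv$, have cost $0$. A perfect matching of $\Gamma(G)$ represents the packing $M$ formed by the edges whose middle edge it omits, and it has cost $n-|M|$. Every packing has a representation, unique up to exchanging slots.

\begin{lemma}\label{lem:classical}
\emph{(Edmonds \cite{Ed}; Kotzig; see \cite{LP})}
\begin{enumerate}[label=(\roman*)]
\item The convex hull of the matchings of a graph is given by $x\ge0$, $x(\delta(a))\le1$ for all nodes $a$, and $x(E(S))\le(|S|-1)/2$ for all odd sets $S$.
\item The convex hull of the perfect matchings is given by $x\ge0$, $x(\delta(a))=1$, and $x(\delta(S))\ge1$ for all odd sets $S$. A perfect matching of minimum cost can be found in polynomial time.
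\item If a connected graph has a unique perfect matching, then this matching contains a bridge.
\end{enumerate}
\end{lemma}

Here $\delta(S)$ is the set of edges leaving $S$. The first three properties in the next lemma are standard (see \cite{FK,vdH}), and the fourth is due to Luczak and McDiarmid \cite{LM}.

\begin{lemma}\label{lem:standard}
For fixed $c>1$, the graph $G\sim G(n,c/n)$ has the following properties with high probability.
\begin{enumerate}[label=\textbf{(P\arabic*)}]
\item $\Delta(G)\le\log n$, $e(G)\le cn$, and at most $\log n$ edges lie on cycles of length at most $\log\log\log n$.
\item For every $\eps>0$ there is $\eta>0$ such that every set of $s\le\eta n$ vertices spans at most $(1+\eps)s$ edges and meets at most $\eps n$ edges.
\item $G$ converges locally to the Poisson$(c)$ Galton--Watson tree. This holds jointly with the giant component, which corresponds to the tree being infinite, and with the core, which corresponds to the edges separating two infinite subtrees.
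\item For every $\eta>0$ there is $\alpha>0$ such that every partition of the giant component into two parts of size at least $\eta n$ is crossed by at least $\alpha n$ edges.
\end{enumerate}
\end{lemma}

We need two further lemmas about matchings.

\begin{lemma}\label{lem:partition}
Let $H$ have $N$ nodes and a unique perfect matching, and let $s\ge1$. Then the nodes can be split into parts of size at most $2s$ so that every matching missing $k$ nodes has at most $kN/s$ edges between different parts.
\end{lemma}

\begin{proof}
Call a union $U$ of edges of the perfect matching \emph{shielded} if, for some set $Q$, it is a union of components of $H-Q$, and $H-Q$ has at least $|Q|$ odd components outside $U$. A matching missing $k$ nodes joins at least $|Q|-k$ nodes of $Q$ to these odd components, so at most $k$ of its edges leave $U$.

The whole node set is shielded. A disconnected shielded set splits into two shielded sets. A connected one has a bridge $ab$ in the perfect matching, with odd sides $A\ni a$ and $A'\ni b$. Then $A-a$ and $A'-b$ are shielded, by $Q+a$ and $Q+b$. Continuing gives a binary tree of shielded sets. Repeatedly choose a deepest set containing at least $s$ unassigned nodes, and make these nodes, at most $2s$ of them, a part. The nodes left at the end form one more part. At most $N/s$ sets are chosen, and every edge between parts leaves one of them.
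\end{proof}

\begin{lemma}\label{lem:pairing}
For every $\tau>0$ there is $\eps>0$ such that the following holds for large $m$. Let $\alpha_1,\dots,\alpha_m$ be pairings of $2m$ points, any two with at most $\eps m$ common pairs, and let $\sigma$ be a uniformly random pairing. Then with probability at least $1-\tau$ some $\alpha_i\cup\sigma$ is a Hamilton cycle.
\end{lemma}

\begin{proof}
Order and orient the pairs of $\sigma$ at random, and reveal all but the last $r_0$ of them, where $r_0$ is a large constant. When $ab$ is revealed, a pairing $\alpha$ \emph{dies} if $ab\in\alpha$. Otherwise we remove $a,b$ and pair their $\alpha$-partners. With $r$ pairs left, $\alpha$ survives a step with probability $\pi_r=1-1/(2r-1)$.

Follow two pairings, and let $u$ be the number of pairs of the first that are not in the second. Both survive a step with probability $1-(r+u)/(r(2r-1))$. The number $u$ is unchanged unless $a$ and $b$ both avoid the common pairs, which has probability at most $u^2/r^2$. In that case $u$ drops by $1$, or by at most $3$ if $a,b$ are within distance $3$ in the union of the pairings. The latter has probability $O(u/r^2)$. So, with $V=r/(u+4)$ and $V'$ its next value,
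\[
\frac{\E[V';\text{ both survive}]}{\pi_r^2V}\le\frac{r-1}{r\pi_r^2}\Big(1-\frac{r+u}{2r^2}+\frac u{r^2}+O(r^{-2})\Big)\le1+O(r^{-2}).
\]
Initially $V\le1/(1-\eps)$, and finally $V\ge r_0/(r_0+4)$. Hence two of the $\alpha_i$ both survive with probability at most $(1+O(\eps+1/r_0))\prod\pi_r^2$. Since $\prod\pi_r=\Omega(m^{-1/2})$, Chebyshev's inequality shows that at least $m^{1/3}$ of them survive with probability $1-O(\eps+1/r_0)-o(1)$.

Call $i$ a \emph{tour} if $\alpha_i\cup\sigma$ is a Hamilton cycle. Orient each such cycle, and let $o_i(a)=\pm1$ be the direction in which it traverses $a\in\sigma$. We claim that if $\eps\le0.1$, then with high probability any two tours satisfy
\begin{equation}\label{eq:orient}
|\rho|\le m^{-1/4},\qquad\text{where }\rho=\frac1m\sum_{a\in\sigma}o_i(a)o_j(a).
\end{equation}
Orientations of $\alpha_i$ and $\alpha_j$ give every point two signs $(s,s')$, recording head or tail, and $\sigma$ must pair $(s,s')$ with $(-s,-s')$. If $ss'=1$ at exactly $2h=(1+\rho)m$ points, this has probability
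\[
\frac{h!\,(m-h)!}{(2m-1)!!}\le m^{O(1)}4^{-m}e^{mI},\qquad I=\tfrac{1+\rho}2\log(1+\rho)+\tfrac{1-\rho}2\log(1-\rho)\ge\tfrac12\rho^2 .
\]
On a cycle of $\alpha_i\cup\alpha_j$ with $2k$ points, the sum of $\prod(1+\rho ss')$ over all orientations is at most $4^k(1+\rho^{2k})$. So there are at most $4^me^{-2mI}(1+\rho^2)^{\eps m}(1+\rho^4)^{m/2}$ orientations with the given $h$. As $\log(1+\rho^4)\le0.7\rho^2$, the value $\rho$ occurs with probability at most $m^{O(1)}e^{-m\rho^2/20}$. This proves \eqref{eq:orient}.

Now pair the four points of $a,b\in\sigma$ in one of the other two ways. A tour $i$ remains a tour under exactly one of these two switches, determined by $o_i(a)o_i(b)$. If there are at least $\log m$ tours, then by \eqref{eq:orient} the average of $o_i(a)o_i(b)$ over the tours has mean square $o(1)$ for random $a,b$. So with high probability a uniformly random triple $(\sigma,a,b)$ has the following property: if there are at least $\log m$ tours, then each switch keeps a third of them.

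By the union bound this holds for all the $O(1)$ rearrangements of the last $2r_0$ points, and all switches among them. Every survivor is a tour for some rearrangement, so one rearrangement has $\Omega(m^{1/3})$ tours. It is $O(1)$ switches away from $\sigma$, so $\sigma$ has a tour.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

\textbf{Proof outline:} We show that $G$ has very many optimal packings, and that they close up into cycles almost independently, so that one of them is a single cycle.

In Section \ref{sec:tree} we solve the fractional packing problem on the Poisson tree, and show that it has ties at a positive proportion of the vertices. In Section \ref{sec:structure} we use integrality to turn these approximate ties into exponentially many exactly optimal packings of $G$. We also show that a large packing can be rerouted between most pairs of vertices at bounded cost. In Section \ref{sec:pieces} we find paths of degree-$2$ vertices that all near-optimal packings use, and that can be reattached arbitrarily without changing the optimization problem. Their attachment is therefore uniformly random. Every long cycle of a canonical optimal packing contains many of them. In Section \ref{sec:merge} we apply Lemma \ref{lem:pairing} to this random attachment.

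\subsection{A recursion on the Poisson tree}\label{sec:tree}

For reals $x_1,\dots,x_d$, let $x_{(1)}\ge x_{(2)}$ be the two largest, taken to be $-\infty$ when absent. Put
\[
F_\beta(x)=\frac1\beta\log\frac{e^\beta\sum_ie^{\beta x_i}}{1+e^\beta\sum_{i<j}e^{\beta(x_i+x_j)}},\qquad F_\infty(x)=\min\{1+x_{(1)},-x_{(2)}\}.
\]
For $d\ge1$ these differ by at most $2\beta^{-1}\log(d+1)$. For each positive integer $\beta$, the Schauder--Tychonoff theorem gives a random variable $X=X_\beta$ with the same law as $F_\beta(X_1,\dots,X_D)$ truncated to $[-\beta,\beta]$. Here $D$ is Poisson$(c)$ and the $X_i$ are independent copies of $X$. We let $\beta\to\infty$, passing to subsequences freely.

Write $p(t)=c\,\pr(X>t)$ and $z(t)=(p(t),p(-t))$. Let $t=t_\beta\ge-\frac12$, and suppose that for every fixed $K$ the probability that $X$ is within $K/\beta$ of $\pm t$ or $\pm(t+1)$ tends to $0$. The formula for $F_\infty$ then gives
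\begin{align}
p(t+1)&=c\,p(t)e^{-p(-t-1)}+o(1)&&\text{if }t+1<\beta,\label{eq:p}\\
p(-t)&=c(1+p(t))e^{-p(t)}-ce^{-p(-t-1)}+o(1)&&\text{if }t<\beta.\label{eq:q}
\end{align}
Together these say that $z(t)=\Phi(z(t+1))+o(1)$, where
\[
\Phi(p,q)=\big(p',\ c(1+p')e^{-p'}-ce^{-q}\big),\qquad p'=pe^q/c .
\]

The map $\Phi$ is analytic and injective on $\mathbb R^2$, has Jacobian $1$, and preserves the sign of $p$. Its fixed points are $(0,0)$, the saddle $(0,c\theta)$, and points with $q=\log c$ and $p\ne0$. We call the last kind \emph{oscillatory}. The only one with $p>0$ is $(\log c,\log c)$.

No nonconstant orbit converges to an oscillatory point with both coordinates monotone. Otherwise, normalizing the displacement and taking a limit, we would get a nonzero vector whose iterates under $D\Phi$ stay in a closed quadrant. The trace of $D\Phi$ is $2-cp^2e^{-p}$, so each coordinate would give a nonnegative sequence with $x_{j+1}-2x_j+x_{j-1}=-cp^2e^{-p}x_j$. Such a sequence vanishes.

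\begin{lemma}\label{lem:tight}
Every weak limit of $X_\beta$ on $[-\infty,\infty]$ has mass $0$ at $+\infty$ and mass $1-\theta$ at $-\infty$. The same holds if $X_\beta$ is defined with a parameter $c_\beta\to c$.
\end{lemma}

\begin{proof}
By averaging, choose $s=s_\beta\in(0,1)$ such that $X$ is within $\beta^{-1/2}$ of $\pm s+\mathbb Z$ with probability $o(1)$. The points $z_j=z(s+j)$ have monotone coordinates and satisfy $z_j=\Phi(z_{j+1})+o(1)$ uniformly for $0\le j\le\beta-2$. So $z^*=\lim_j\lim_\beta z_j$ is a fixed point, and we must show that it is $(0,c\theta)$.

Suppose that $z^*$ is $(0,0)$ or $(\log c,\log c)$. By \eqref{eq:q}, the point $z_{\beta-1}=(p,q)$ satisfies $q=c(1+p)e^{-p}-ce^{-c}+o(1)$, so it stays away from $z^*$. Centre the sequence $(z_j)$ at the first large index at which it leaves a small fixed neighbourhood of $z^*$, and let $\beta\to\infty$. This gives a nonconstant $\Phi$-orbit converging to $z^*$, along which $p\ge0$ is nondecreasing and $q\ge0$ is nonincreasing. This is impossible at the oscillatory point. At $(0,0)$ it forces $p\equiv0$, but positive orbits of $q\mapsto c(1-e^{-q})$ do not tend to $0$.
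\end{proof}

The next lemma is the source of the ties.

\begin{lemma}\label{lem:atom}
There are $K,\delta>0$ and, along a subsequence, numbers $t_\beta\ge1$ such that $\pr(|X_\beta-t_\beta|\le K/\beta)\ge\delta$.
\end{lemma}

\begin{proof}
Since $F_\beta(x_1)=1+x_1$, it suffices to find any bounded sequence $t_\beta$ with this property. Suppose there is none. Take limits in $\beta$ along an ultrafilter, and write $z[t]$ and $p[t]$ for the limits of $z(t_\beta)$ and $p(t_\beta)$, where $t=(t_\beta)$ is bounded. Then $z[t]=\Phi(z[t+1])$ whenever $t\ge-\frac12$. By Lemma \ref{lem:tight}, $z[t+j]\to(0,c\theta)$ as $j\to\infty$, so $z[t]$ lies on the unstable manifold of the saddle.

The expanding eigenvalue is $\lambda=e^{c\theta}/c$. The unstable manifold is the image of an injective analytic immersion $\gamma=(P,Q):\mathbb R\to\mathbb R^2$ with $\gamma(\lambda\zeta)=\Phi(\gamma(\zeta))$, $\gamma(0)=(0,c\theta)$ and $P'(0)=1$. Note that $P(\zeta)$ has the sign of $\zeta$. The parameter of $z[t]$ is $\lim_j\lambda^jp[t+j]$, which is nonincreasing in $t$.

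We have $p[-\frac12]>p[\frac12]$. Otherwise $z[\frac12]$ would be a fixed point on the diagonal, and by injectivity it would equal every $z[\frac12+j]$. By our supposition, $p[t]$ takes all intermediate values for $|t|\le\frac12$. Moreover $z[-t]$ is $z[t]$ with its coordinates exchanged. So a compact arc of $\gamma$ meets its mirror image infinitely often. By analyticity there is a decreasing analytic function $\psi$ on an interval such that
\[
P(\psi(\zeta))=Q(\zeta),\qquad Q(\psi(\zeta))=P(\zeta).
\]

Continue $\psi$ to the right as far as possible, up to $\zeta_+\le\infty$, where it tends to $\psi_+\ge-\infty$. The two limits are not both finite, since analytic arcs that share a half-arc coincide near its end. Suppose exactly one is finite. Then $\gamma$ converges at $+\infty$ or at $-\infty$, along an analytic arc, to a point whose mirror image lies on $\gamma$. This point is fixed by $\Phi$, and is approached with eventually monotone coordinates, so it is not oscillatory. It is not $(0,c\theta)$, near which $\Phi$ increases $|p|$. It is not $(0,0)$, which does not lie on $\gamma$. Hence $\zeta_+=\infty$ and $\psi_+=-\infty$.

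For large $\zeta$ we now have $Q(\zeta)=P(\psi(\zeta))<0$, and
\[
Q(\lambda\zeta)\le c\big(1-e^{-Q(\zeta)}\big)\le cQ(\zeta).
\]
So for some large $\zeta$ the point $\gamma(\psi(\zeta))$ has $p=Q(\zeta)\le-1$ and $q=P(\zeta)>0$. But every point in the image of $\Phi$ with $p\le-1$ has $q<0$. This is a contradiction.
\end{proof}

We now return to $G$. A \emph{potential} assigns a real number $y(v,e)$ to each incidence in the core, with $y(u,e)=-y(v,e)$ for $e=uv$. A \emph{state} at a core vertex $v$ is either the empty set, of value $0$, or a pair $\{e,e'\}$ of core edges at $v$, of value $1+y(v,e)+y(v,e')$. Let $\val(v)$ be the largest value of a state at $v$, and call the states attaining it \emph{tight}. The values of the states of a packing $M$ sum to $|M|$, so
\begin{equation}\label{eq:weak}
|M|\le\sum_{v\in V(M)}\val(v).
\end{equation}

\begin{lemma}\label{lem:fractional}
There are $f=f(c)>0$ and $\kappa>0$ such that for every $\eps>0$ there is $T$ for which the following hold with high probability.
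\begin{enumerate}[label=\textbf{(P\arabic*)},start=5]
\item Some potential with values in $\frac12\mathbb Z\cap[-T,T]$ has $\sum_v\val(v)\le(f+\eps)n$.
\item There is a random subgraph $N$ of the core, of maximum degree at most $2$, with $\E|N|\ge(f-\eps)n$ and with at most $\eps n$ vertices of degree $1$ in expectation. At least $\kappa n$ vertices have exactly three core edges, each with $\kappa\le\pr(e\in N)\le1-\kappa$.
\item $(f-\eps)n\le\Lmax(G)\le R(G)\le(f+\eps)n$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Kolmogorov's extension theorem, the Poisson tree carries messages $X_{u\to v}$, each equal to the truncation of $F_\beta$ applied to the other messages entering $u$. The branches at the root, with the messages they send to it, are independent and identically distributed, and these messages have law $X_\beta$. The same holds for the two sides of a typical edge. Messages from finite subtrees tend to $-\infty$, so by Lemma \ref{lem:tight} those from infinite subtrees are bounded in probability, locally uniformly in $c$.

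At a vertex $v$ with incoming messages $X_i$, put $w(\emptyset)=0$ and $w(\{i,j\})=1+X_i+X_j$. Let $\pi_v$ be the probability distribution proportional to $e^{\beta w}$. Under $\pi_v$, edge $i$ has log-odds $\beta(X_i+F_\beta((X_j)_{j\ne i}))$. So the two ends of an edge give it the same probability unless a message is truncated. With probability $1-o(1)$ neither message exceeds $\beta/2$, and then a truncation makes both probabilities $o(1)$. Let $f$ be the limit of $\E[1-\pi_v(\emptyset)]$ at the root, along a subsequence as in Lemma \ref{lem:atom}.

\medskip\noindent\textbf{(P5).} Put $y(v,uv)=(X_{u\to v}-X_{v\to u})/2$. At $v$ this reads $y_i=X_i-m_i/2$, where $m_i$ is the sum of the two messages on edge $i$. Up to $o(1)$, the number $m_i$ lies between $0$ and $\max_{s\ni i}w(s)-\max_{s\not\ni i}w(s)$.

With high probability a sample $s$ from $\pi_v$ maximizes $w$ up to $o(1)$ and uses only core edges. If $|s\triangle s'|=2$, then $m_i$ for $i\in s\setminus s'$, and $-m_i$ for $i\in s'\setminus s$, are at most $w(s)-w(s')+o(1)$. Hence the $y$-value of $s$ is at least that of $s'$, up to $o(1)$. Comparison with a disjoint pair $s'$ is the sum of two such comparisons. So $s$ is tight up to $o(1)$.

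Truncate $y$ to $[-T,T]$. A tight pair stays tight, and a tight empty state stays within $1$ of tight. By antisymmetry, the expected sum of the truncated $y$ over $s$ is $o(1)$. So $\E\val(v)\le f+\eps/2$ for large $T$ and $\beta$, and $T$ can be chosen locally uniformly in $c$.

Replace $y$ by its conditional expectation given the tree. By convexity this does not increase $\E\val(v)$. Approximate the result by an antisymmetric function of a bounded neighbourhood of the edge, and apply this function to $G$, using (P3). Finally replace each value $y$ by $\frac12(\lfloor y+u\rfloor+\lceil y-u\rceil)$, with a single uniform $u\in(0,1)$. This map is odd, monotone, and commutes with adding $1$, so tight states stay tight. It preserves means, so for some $u$ it does not increase $\sum\val(v)$.

\medskip\noindent\textbf{(P6).} Take a weak limit of the tree marked with the $\pi_v$, and then the conditional expectation $\bar\pi_v$ given the tree. The two ends of each edge now give it exactly the same probability, which is $0$ outside the core. By Lemma \ref{lem:atom}, with probability bounded away from zero the root has degree $3$ and all incoming messages are within $K/\beta$ of $t_\beta$. Its three pairs then have comparable probabilities, each at least that of $\emptyset$. So with positive probability the root has degree $3$ and its three edges have $\bar\pi$-probabilities in $(0,1)$. This determines $\kappa$.

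Approximate $\bar\pi_v$ by a function of a bounded neighbourhood, and apply it to $G$. In $\Gamma(G)$, give $v_1v_2$ the probability of $\emptyset$, and $v_i(v,e)$ half the probability of $e$ at $v$. Give the middle edge of $e$ the smaller of the two probabilities that $e$ is omitted. Fix a large $k$, and set the weights to zero at gadgets of vertices on cycles of length at most $k$.

On any forest of $G$, the states can be coupled along the edges so that a random matching dominates these weights $x$. So the inequalities of Lemma \ref{lem:classical}(i) hold for $|S|\le k$, and $(1-1/k)x$ satisfies all of them. Take a random matching with these marginals. It misses an arbitrarily small proportion of the nodes in expectation. Let $N$ consist of the core edges both of whose nodes are matched to slots.

\medskip\noindent\textbf{(P7).} The upper bound is \eqref{eq:weak}. For the lower bound, take $1<c'<c$ and expose $G$ as $G(n,c'/n)$ together with independent sprinkled edges. For any fixed large $k$, property (P6) at $c'$ gives disjoint $k$-vertex paths covering $(f(c')-\eps)n$ vertices. Draw an arc from one path to another if a sprinkled edge joins the last $k^{2/3}$ vertices of the former to the first $k^{2/3}$ vertices of the latter. This is a binomial random digraph of mean degree $\Omega(k^{1/3})$, so it has a cycle through a $1-o_k(1)$ proportion of its vertices \cite{KLS}. Hence $\Lmax(G)\ge(f(c')-2\eps)n$.

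It remains to compare $f(c')$ with $f(c)$. Extend the potential of (P5) at $c'$ by zero to the core of $G$. The bound $T$ is uniform and the density of core edges is continuous in $c$. So for $c'$ close to $c$ the extension has $\sum\val(v)\le(f(c')+2\eps)n$. By (P6) at $c$, with accuracy much smaller than $\eps/T$, this sum is at least $(f(c)-\eps)n$. Thus $f(c')\ge f(c)-3\eps$.
\end{proof}

\subsection{Properties of large packings}\label{sec:structure}

In this section $G$ is any graph with properties (P1)--(P7), and $n$ is large. Let $\eps_0<f/4$ be a small constant, fixed in Lemma \ref{lem:flex}, and let $y$ be the potential of (P5) with $\eps=\eps_0$. Call a packing \emph{large} if it has size at least $(f-\eps_0)n$. A state that is not tight loses at least $\frac12$, so a large packing has at most $4\eps_0n$ such states.

Define a subgraph $\Gamma_y$ of the gadget graph of the core as follows. Keep all middle edges. Let $y_1\ge y_2$ be the two largest potentials at $v$. If $1+y_1+y_2\le0$, keep $v_1v_2$. If $1+y_1+y_2\ge0$, join $v_i$ to the nodes $(v,e)$ with $y(v,e)=y_i$, for $i=1,2$. The states representable in $\Gamma_y$ are exactly the tight ones.

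Label $(v,e)$ by $y(v,e)$, and label $v_i$ by $-y_i$, or by $\frac12$ if $1+y_1+y_2<0$. The cost of every edge of $\Gamma_y$ is the sum of the labels of its ends. So switching along an alternating cycle of $\Gamma_y$ preserves cost, and switching along an alternating path changes it by $O(T)$.

Let $M$ be a large packing, and let $\hat M$ represent it, using edges of $\Gamma_y$ at all tight states. For $X\subseteq V(G)$, let $X'$ be $X$ together with the vertices where $M$ is not tight. Let $H(X)$ consist of $\hat M$ and the edges of $\Gamma_y$ that avoid the gadgets of $X'$, except those joining a slot to a node $(v,e)$ that $\hat M$ matches to the other slot. Every tight state outside $X'$ is still representable in $H(X)$. Every $\hat M$-alternating cycle of $H(X)$ contains a middle edge, so it gives a different packing of the same size, agreeing with $M$ at $X$.

\begin{lemma}\label{lem:flex}
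If $\eps_0$ is small enough, then for every large packing $M$ and every $X$ with $|X|\le\eps_0n$, the graph $H(X)$ has an $\hat M$-alternating cycle.
\end{lemma}

\begin{proof}
Suppose not, so that $H=H(X)$ has a unique perfect matching. Take $\eta$ from (P2) with $\eps=\kappa/(10c)$, and apply Lemma \ref{lem:partition} with parts of size at most $\eta n$.

Take $N$ from (P6), with accuracy much smaller than $\eps_0/T$. It has a tight state at all but $O(\eps_0n)$ vertices in expectation. Represent it by a matching $\hat N$ of $H$, discarding edges where this is impossible. By (P2) and Lemma \ref{lem:partition}, the expected number of nodes not covered by an edge of $\hat N$ lying within a part is at most $\eps_1n$, where $\eps_1\to0$ as $\eps_0\to0$.

Put $\phi_e=\min\{\pr(e\in N),\pr(e\notin N)\}$, and fix large constants $D$ and $J$. For some $\delta\in\{\kappa(4D)^{-i}:0\le i<J\}$, at most $cn/J$ edges have $\delta/(4D)\le\phi_e<\delta$. Call $v$ \emph{regular} if it has degree at most $D$, meets none of these edges, and with probability at least $1-\delta/4$ has its whole gadget covered by edges of $\hat N$ lying within parts. Choose $D,J$ large and then $\eps_0$ small. By Markov's inequality and (P2), the degrees of the irregular vertices then sum to at most $\kappa n/4$.

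Let $F_j$ be the graph of edges with $\phi_e\ge\delta$ whose two nodes lie in the $j$th part. At a regular vertex $v$, every edge with $\phi_e\ge\delta$ lies in some $F_j$. When the gadget of $v$ is covered within parts, the number of its nodes in part $j$ that are covered by middle edges has a fixed parity. If $v$ had degree $1$ in $F_j$, this would determine the status of that edge with probability at least $1-\delta/2$, which is impossible. So regular vertices never have degree $1$ in an $F_j$. In particular, each regular one among the $\kappa n$ vertices of (P6) has degree $3$ in some $F_j$. Therefore
\[
2\sum_j\big(|F_j|-|V(F_j)|\big)=\sum_j\sum_{v\in V(F_j)}(d_{F_j}(v)-2)\ge\kappa n/2 .
\]
By (P2) the left side is at most $2\cdot\frac{\kappa}{10c}\cdot2cn$, a contradiction.
\end{proof}

Let $\xi$ assign independent uniform signs to all pairs of vertices. Order packings first by size, then by $\xi(M)=\sum_{e\in M}\xi_e$, and then lexicographically. The \emph{$\xi$-best} member of a family is its largest in this order. Comparing two packings involves only their symmetric difference.

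\begin{lemma}\label{lem:diverse}
There are $\eta,\delta_0>0$, depending only on $c$, with the following properties.
\begin{enumerate}[label=(\roman*)]
\item Any two large packings have more than $3\eta n$ common branch vertices.
\item Forbid any set of cycles of bounded length, and suppose that some remaining packing is large. For independent $\xi,\xi'$, the $\xi$-best and $\xi'$-best remaining packings satisfy $|M\setminus M'|\ge\delta_0n$ with probability $1-e^{-\Omega(n)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By \eqref{eq:weak}, the sum of $\val$ over the common vertices is at least $(f-3\eps_0)n$, so there are $\Omega(n)$ of them. Apart from $o(n)$ exceptions, a common vertex of core degree $2$ lies on a path of such vertices that both packings use, together with the branch vertices at its ends. By (P3), all but an arbitrarily small proportion of them lie on paths of bounded length.

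(ii) Let $\mathcal O$ be the family of remaining packings of maximum size. Apply Lemma \ref{lem:flex} with all short cycles inside $X$. It shows that no member of $\mathcal O$ is determined by the status of $\eps_0n/2$ edges. On the other hand, repeatedly fixing an undetermined edge to its less common status isolates a member in at most $\log_2|\mathcal O|$ steps. So $|\mathcal O|\ge2^{\eps_0n/2}$.

By the Sauer--Shelah lemma, $\mathcal O$ shatters a set of $\Omega(n)$ edges. Choosing a member according to the signs on this set shows that $\E\xi(M)=\Omega(n)$. By the bounded differences inequality, $\xi(M)-\xi(M')=\Omega(n)$ with probability $1-e^{-\Omega(n)}$.
\end{proof}

A \emph{route} between distinct vertices $u,s$ is an edge set $\tau$ such that $M\triangle\tau$ has degree $1$ at $u$ and $s$, and degree $0$ or $2$ elsewhere. Its \emph{cost} is $|M|-|M\triangle\tau|$. A route contains a path from $u$ to $s$, since these are its only vertices of odd degree. Let $U_K(G)$ be the set of vertices in components of order at least $K$.

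\begin{lemma}\label{lem:routes}
For every $\eta_1>0$ there are $K,t_0$ such that the following holds for every large packing $M$ and every set $Q$ of at most $\sqrt n$ vertices. For all but $\eta_1n^6$ sextuples $(u_1,u_2,u_3,s_1,s_2,s_3)$ in $U_K(G-Q)$, there are three vertex disjoint routes in $G-Q$, of cost at most $t_0$ each, between $u_i$ and $s_i$.
\end{lemma}

\begin{proof}
We prove the following statement about single routes. For all $\eta',\lambda>0$ there are $\lambda'>0$ and $t_0$ such that, if $|X|\le\lambda'n$, then all but $\eta'n^2$ pairs in the giant component have a route of cost at most $t_0$ that avoids $X$ and touches at most $\lambda n$ vertices. The lemma follows by applying this three times, with $\lambda_1\ll\lambda_2\ll\lambda_3$, and adding each route to $X$. Indeed, by (P3) few vertices of $U_K(G)$ lie outside the giant component when $K$ is large.

For a node $a$, an \emph{$a$-path} is an $\hat M$-alternating path in $\Gamma(G)$ that starts at $a$, has its first and last edges in $\hat M$, and avoids the gadgets of $X$. It has \emph{level} $t$ if it has at most $t$ edges outside $\Gamma_y$ and at most $\lambda n/2+t$ nodes. A path of bounded level between slots of $u$ and $s$ gives a route as required.

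\emph{Step 1. For some $\kappa'=\kappa'(\lambda)>0$, there are $\kappa'n$ nodes $a$ whose $a$-paths of level $0$ meet $\kappa'n$ nodes.} Consider the components of the union of all alternating cycles in $H(X)$. Their middle edges define edge disjoint connected subgraphs of $G$. Each contains a cycle, so there are $o(n)$ of them. If all had a sufficiently small linear number of vertices, then by (P2) deleting $\eps_0n/2$ edges would turn them into forests. Adding an end of each deleted edge to $X$ would contradict Lemma \ref{lem:flex}. So some component $D$ has $\Omega(n)$ nodes.

An $a$-path can be stopped where it first meets an alternating cycle, and then continued around that cycle. So for every $a\in D$, the $a$-paths inside $D$ cover $D$. If all of them have at most $\lambda n/2$ nodes, we are done. Otherwise we use the subpaths of a single long one.

\emph{Step 2. For all $\kappa'',\eta''>0$ there is $t'$ such that, if the $a$-paths of level $t$ meet $\kappa''n$ nodes, then all but $\eta''n$ vertices of the giant component have a slot that ends an $a$-path of level $t+t'$.} Fix a large $k$. Divide all but $o(n)$ vertices into \emph{cells}, which are $k$-vertex subpaths of $M$ and single vertices outside $M$. Discard the cells that meet $X$ or contain the vertex of $a$. A cell is \emph{reached} by a path that meets one of its gadgets.

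Stop an $a$-path where it first reaches a cell. If the cell is a single vertex, the path continues through its two slots. If the path enters a subpath of $M$ along an edge of $M$, it can continue along that subpath, removing its edges one at a time, and can end at a slot of any of its vertices. If it enters at a vertex $z$ by an edge outside $M$, it can do the same in either direction from $z$, and so can end at a slot of any vertex except $z$. From each vertex obtained in this way, every adjacent cell either has been reached already or is reached in at most four more steps. All this raises the level by $O(k)$.

Thus at most $n/k$ vertices of reached cells are exceptional. Suppose that more than $\eta''n/2$ vertices of the giant component lie outside reached cells. By (P4), at least $\alpha n$ edges leave the reached cells. Take $k$ large and then $\lambda'$ small. By (P2), at most half of these edges meet exceptional or discarded vertices, and the others lead to $\Omega(n)$ new vertices. So Step 2 follows after boundedly many rounds.

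Apply Step 2 to the nodes of Step 1. For all but $2\eta''n$ vertices $u$ of the giant component, some slot of $u$ ends paths of bounded level from $\kappa'n/4$ of these nodes. Reverse these paths, and apply Step 2 again with this slot as $a$.
\end{proof}

\subsection{Paths that can be reattached}\label{sec:pieces}

Fix an integer $B\ge0$, and let $\eta$ be as in Lemma \ref{lem:diverse}. Constants $w$ and $t>B$, depending only on $c$ and $B$, are chosen below. Put $A=2w+7t+1$. The following definitions apply to any graph $G$ on $n$ vertices, and we write $R=R(G)$.

\begin{itemize}
\item A vertex $v$ is \emph{linked} to $x\ne v$ if there are a packing $M$ and disjoint edge sets $\tau_1,\tau_2,\tau_3$, each containing a path from $v$ to $x$, such that $M$ and the three sets $M\triangle\tau_i\triangle\tau_j$ $(i<j)$ are packings of size at least $R-t$, one of which misses $v$.
\item A vertex is \emph{central} if it is linked to all but at most $\eta n$ branch vertices of some packing of size at least $R-B$.
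\item $G$ is \emph{coherent} if any two packings of size at least $R-B$ have more than $2\eta n$ common branch vertices.
\item In a coherent graph, a \emph{piece} is a maximal path of degree-$2$ vertices with at least $A$ vertices, subject to the following condition. Each of its two outer neighbours is joined to a central vertex by a path of at most $w$ edges, on which all vertices other than that central vertex have degree at most $3$. A graph that is not coherent has no pieces.
\end{itemize}

Removing the $m$ pieces leaves $2m$ half-edges, called \emph{ports}. A \emph{reattachment} of $G$ joins the $2m$ ends of the pieces to the ports by an arbitrary bijection.

\begin{lemma}\label{lem:reattach}
In every reattachment of $G$, every packing of size at least $R-t$ uses all the pieces. Every reattachment has the same value of $R$, the same pieces and the same ports as $G$.
\end{lemma}

\begin{proof}
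Apply Lemma \ref{lem:classical}(ii) to $\Gamma(G)$. A vector that satisfies the degree constraints and is symmetric under exchanging slots has weight at least $1$ on every cut separating two slots of one vertex. So the constraints for such cuts can be dropped without changing the optimum. By linear programming duality there are reals $p_a$, with $p_{v_1}=p_{v_2}=:p_v$, and weights $z_S\ge0$ on the remaining odd sets, such that
\[
\sum_ap_a+\sum_Sz_S=n-R,\qquad p_a+p_b+\rho(a,b)\le\operatorname{cost}(ab)\quad\text{for every edge }ab .
\]
Here $\rho(a,b)$ is the total weight of the sets separating $a$ from $b$. It is a pseudometric, and we write $v$ for either slot of $v$. If $\hat M$ represents a packing $M$, then $R-|M|$ is the sum of the slacks of the edges of $\hat M$ and of the nonnegative terms $z_S(|\hat M\cap\delta(S)|-1)$.

Suppose $v$ is linked to $x$. Each edge of each $\tau_i$ is used by exactly two of the four packings. So if $S$ separates $v$ from $x$, then each $\tau_i$ contributes at least two crossings of $\delta(S)$ to the four matchings. The four terms $|\hat M\cap\delta(S)|-1$ therefore sum to at least $2$, and $\rho(v,x)\le2t$. The packing that misses $v$ gives $0\le1-2p_v\le t$. By coherence, any two central vertices are linked to a common vertex. Hence
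\begin{equation}\label{eq:central}
\rho(v,v')\le4t,\qquad p_a+\rho(a,v)\le|p_v|\le t/2
\end{equation}
for all central $v,v'$ and all nodes $a$ in the gadget of $v$.

Now choose zero or two half-edges at each vertex of $G$. Suppose that the two halves of an edge disagree on only $j$ edges, each meeting a central vertex. We claim that at most $R+3tj$ vertices are used. The choice gives a matching of $\Gamma(G)$ missing one node of each such edge. If that node is not in the gadget of the central vertex, match it by its middle edge, and uncover a slot of the central vertex instead. Let $D$ be the resulting set of $j$ uncovered nodes. The matching crosses every odd set $S$ with $|S\cap D|$ even, so its cost is at least
\[
n-R-\sum_{a\in D}p_a-\sum_{|S\cap D|\text{ odd}}z_S .
\]
Pair up the nodes of $D$. The last sum is at most the sum of $\rho$ over the pairs, so \eqref{eq:central} proves the claim.

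Let $N$ be a packing in a reattachment that omits $j$ pieces. Copy its half-edges to $G$, and add all vertices of the omitted pieces. There are disagreements at $2j$ ports. Move each of them to an edge at a central vertex, by flipping two half-edges at each earlier vertex of the path in the definition of a piece. These vertices have degree at most $3$, so every even choice at them is allowed. Each move loses at most $w$ vertices. Thus $|N|+jA-2jw\le R+6tj$, that is, $|N|\le R-j(t+1)$.

So packings of size at least $R-t$ use all pieces, and they are the same in every reattachment, apart from the attaching edges. In particular the pieces lie in the core, the branch vertices are unchanged, and the sets $\tau_i$ of a link avoid the pieces. Links, coherence and central vertices are therefore unchanged. So are the pieces, since a path of at most $w$ edges cannot cross one.
\end{proof}

Reattachment thus partitions the graphs on $n$ vertices into classes, and it preserves the number of edges. \emph{Given the class of $G(n,c/n)$, the pieces are attached by a uniformly random bijection.}

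We next show that pieces are plentiful. Fix $\ell\ge2$ and $\xi$, and let $M=M_\xi(G)$ be the $\xi$-best packing with no cycle of length at most $\ell$. Deleting edges outside $M$ does not change $M$. Let $\cG$ be the set of graphs that satisfy (P1)--(P7) and $R-R_\ell\le B$. Let $\cG^+$ consist of the graphs obtained from these by deleting at most $\log^4n$ edges outside $M$.

Graphs in $\cG^+$ still satisfy (P1), (P2) and $R-R_\ell\le B$. They are coherent, by Lemma \ref{lem:diverse}(i). They also satisfy Lemma \ref{lem:routes} for $M$ and $|Q|\le n^{1/3}$, with $2\eta_1$ in place of $\eta_1$, as we see by adding the ends of the deleted edges to $Q$.

A \emph{$k$-arc} is a cycle of $M$ of length $k$, or a $k$-vertex subpath of a cycle of $M$ of length at least $k+2$. A \emph{window} is a subpath of $M$ with at most $w$ vertices, with a chosen interior vertex, its \emph{centre}, and with three \emph{side edges} outside $M$, one at the centre and one at each end.

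Let $P$ be an arc and put $G_0=G-V(P)$. A triple of vertices of $G_0$ is \emph{certified} if the following holds for all but $\eta n/2$ branch vertices $x$ of $G_0$ on $M$. There is a window $W$ in $G_0$ with centre $x$, and there are three vertex disjoint routes in $G_0$, avoiding the path of $W$ and of cost at most $t_0$ each, that join the triple to the outer ends of the side edges of $W$. This depends only on $G_0$ and $M$. A window on $P$ is certified if the outer ends of its side edges form a certified triple.

Put $t=B+2t_0+2w$. Then in a graph of $\cG^+$, \emph{the centre $v$ of a certified window on an arc with at most $\log^2n$ vertices is central.} To see this, extend each of the three routes by its two side edges, and then along the two windows to $v$ and to $x$. Switching $M$ along any two of the resulting sets gives a packing of size at least $R-t$, and the two sets that pass through the ends of the window of $v$ give one that misses $v$.

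\begin{lemma}\label{lem:certified}
Let $w$ be sufficiently large in terms of $\eta$. For every $\eta_2>0$ there are $K,t_0$ such that the following has probability at most $e^{-\log^3n}$: the graph $G$ is in $\cG^+$, and for some arc $P$ with at most $\log^2n$ vertices, more than $\eta_2n^3$ triples in $U_K(G_0)$ are not certified.
\end{lemma}

\begin{proof}
Take $K,t_0$ from Lemma \ref{lem:routes} with a small $\eta_1$, and suppose that the event holds for $P$. For all but $\eta n/4$ branch vertices $x$ of $G_0$ on $M$, the nearest branch vertices on both sides along $M$ are at distance less than $w/2$, and the $(K+2w)$-neighbourhood of $x$ is a tree. Such an $x$ is the centre of a window whose side edges are core edges. So there are $\eta\eta_2n^4/4$ pairs, consisting of a triple and such a window, for which the routes do not exist.

Let $j=\log^4n$. By (P1), there are at least $(\eta\eta_2n^4/8)^j$ sequences of $j$ such pairs in which each window is at distance more than $K+2$ from $P$, from the other windows, and from all the triples. Let $Q$ be the vertex set of $P$ and of the paths of the $j$ windows. Each triple, with the outer ends of the corresponding side edges, forms a sextuple in $U_K(G-Q)$ that is exceptional in the sense of Lemma \ref{lem:routes}.

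We bound the expected number of these configurations. Choose $P$, the window paths and centres, and the set $E_Q$ of edges of $M$ meeting $Q$. The expected number of such choices with $E_Q\subseteq G$ is at most $n^{\log^2n+2}(w^2c^{w+1}n)^j$. Expose $G-Q$. This determines $M$, because $M=M_\xi((G-Q)\cup E_Q)$. So it determines the exceptional sextuples, of which we may assume there are at most $2\eta_1n^6$. The $3j$ side edges are still unexposed, and are present with probability $(c/n)^{3j}$.

By Markov's inequality, the probability of the event is at most
\[
n^{\log^2n+2}\big(16w^2c^{w+4}\eta_1/(\eta\eta_2)\big)^j,
\]
which is small enough when $\eta_1$ is small.
\end{proof}

\begin{lemma}\label{lem:arcs}
The constants can be chosen so that the following holds for some $C,\delta>0$ depending only on $c$ and $B$. For fixed $\ell$, large $n$ and $k\le\log^2n$, the expected number, on the event $G\in\cG$,
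\begin{enumerate}[label=(\roman*)]
\item of $k$-arcs containing fewer than $\delta k$ pieces is at most $Cne^{-\delta k}$;
\item of $k$-cycles of $M$ containing at least $\delta k$ pieces is at most $Ck$;
\item of $k$-cycles of $M$ containing fewer than $\delta k$ pieces is at most $Cke^{-\delta k}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $k$ is larger than any given constant.

\emph{Certified windows.} Fix $\theta'<\theta$ with $ce^{-c\theta'}<1$. For a small $\kappa_1>0$,
\[
\pr\big(\mathrm{Bin}(k,1-e^{-c\theta'})<12\kappa_1k\big)\le c^{-k}e^{-\kappa_1k}.
\]
Take $w\ge1/\kappa_1$ as in Lemma \ref{lem:certified}, and take $\eta_2$ with $2(\eta_2/\theta'^3)^{\kappa_1}\le1/(ec)$. This fixes $K,t_0,t$ and $A$.

Choose a prospective arc $P$ and the set $E_P$ of edges of $M$ meeting it. The expected number of choices with $E_P\subseteq G$ is at most $nc^{k+1}$ for paths and $c^k$ for cycles. Expose $G_0$, which determines $M$ and the certified triples. By (P3) and Lemma \ref{lem:certified}, we may assume that $U=U_K(G_0)$ has more than $\theta'n+1$ vertices and at most $\eta_2n^3$ uncertified triples.

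Now expose the other edges between $P$ and $U$. With probability at least $1-c^{-k}e^{-\kappa_1k}$, at least $12\kappa_1k$ vertices of $P$ have such an edge. For the first $12\kappa_1k$ of them choose one such edge at random, and group these vertices into consecutive triples. The outer ends are independent and uniform. So the probability that $\kappa_1k$ of the triples of outer ends are uncertified is at most $(ec)^{-k}$. At most $\kappa_1k$ triples span more than $w$ vertices of $P$.

It follows that on $\cG^+$ the expected number of $k$-arcs without $2\kappa_1k$ disjoint certified windows is $O(ne^{-\kappa_1k})$, and the expected number of such cycles is $O(e^{-\kappa_1k})$.

\emph{From windows to pieces.} Consider any other $k$-arc $P$, and group its certified windows into blocks of $A+2$. For suitable constants $\kappa_2$ and $w_1$, we obtain $2\kappa_2k$ disjoint \emph{stretches}. These are subpaths with at most $w_1$ vertices that begin and end with certified windows having at least $A$ vertices between them. By (P2), at least $\kappa_2k$ of them meet no chord of $P$. A stretch is \emph{clean} if its six side edges are the only edges outside $M$ that meet it. In $\cG^+$, the part of a clean stretch between its two windows is a piece, and distinct clean stretches give distinct pieces.

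Let $j=\delta k$, and suppose that $P$ has fewer than $j$ clean stretches. Choose $j$ of the $\kappa_2k$ stretches and clean them by deleting edges. The resulting graph $G'$ has the same $M$ and the same $G_0$, so the same certified triples. In $G'$ the arc $P$ has at least $j$ and at most $(2w_1^2+1)j$ clean stretches. So, given $(G',P)$, there are at most $2^{(2w_1^2+1)j}$ possibilities for the chosen stretches. For each of these, the graphs $G$ leading to $G'$ have total probability at most $e^{2cw_1j}$ times that of $G'$. There were at least $(\kappa_2/\delta)^j$ choices of stretches. Hence, if $\delta\le\kappa_1$ is small enough,
\begin{equation}\label{eq:clean}
\sum_{(G,P)}\pr(G)\le e^{-\delta k}\sum_{(G',P)}\pr(G'),
\end{equation}
where the left sum is over any set of pairs as above and the right sum is over their images. A graph has at most $n$ arcs with $k$ vertices. This proves (i), even on $\cG^+$. In particular, the probability that $G\in\cG^+$ has fewer than $\sqrt n$ pieces is $o(1/n)$.

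\emph{Counting cycles.} We prove (ii) on $\cG^+$, and may assume that there are $m\ge\sqrt n$ pieces. Call a cycle \emph{short} if it has length at most $\ell$. Let $Z$ be a $k$-cycle of $M$ with at least $\delta k$ pieces. By (P2), short cycles are disjoint, and for large $n$ fewer than $\delta k/\ell$ of them meet $Z$. So $Z$ has a piece $a$ on no short cycle. By (P1), at least $m/2$ pieces $b$ lie neither on $Z$ nor on a short cycle.

Exchange the ports of an end of $a$ and an end of $b$. This merges $Z$ into another cycle of $M$. No short cycle of the graph is destroyed, so no forbidden packing becomes allowed. By Lemma \ref{lem:reattach}, the merged packing is $M_\xi$ of the new graph. In it, $a$ and $b$ are within distance $k$ along the packing, so the exchange can be reversed in $O(mk)$ ways. This proves (ii).

Finally, apply \eqref{eq:clean} to cycles in graphs of $\cG$. The images lie in $\cG^+$ and have at least $\delta k$ pieces on $P$. So (iii) follows from (ii).
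\end{proof}

\subsection{Finding a single cycle}\label{sec:merge}

Let $\xi_1,\dots,\xi_n$ be independent sign vectors, independent of $G$.

\begin{lemma}\label{lem:merge}
For all $B\ge0$ and $\tau>0$ there is $\ell_0$ such that, for each $\ell\in\{2,\ell_0\}$,
\[
\pr\big(R-R_\ell\le B,\text{ and every }M_{\xi_i}(G)\text{ has two or more cycles longer than }\ell_0\big)\le\tau+o(1).
\]
\end{lemma}

\begin{proof}
Take $\ell_0$ large, and put $\eps=\ell_0^{-1/2}$ and $k_0=\ell_0^{1/4}$. \emph{Mark} each piece independently with probability $\eps$. Let $m$ be the number of pieces and $m'$ the number of marked ones. Let $\mathcal F$ record the signs, the marks, and all of $G$ except the attachment of the marked pieces to their $2m'$ ports. Given $\mathcal F$, this attachment is uniform.

Let $M_i$ be the $\xi_i$-best packing in which every cycle of length at most $\ell$ contains a marked piece. Let $\mathcal E$ be the event that these packings have size at least $R-B$ and that $m'\ge\sqrt n$. By Lemma \ref{lem:reattach}, $\mathcal E$ is determined by $\mathcal F$. On $\mathcal E$, so is $M_i$ apart from the attaching edges, and hence so is the pairing $\alpha_i$ in which $M_i$ joins the marked ports. By Lemma \ref{lem:arcs}(i), $R-R_\ell\le B$ implies $\mathcal E$ except with probability $o(1)$.

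\emph{Most $M_i$ are well covered by pieces.} Call a packing \emph{flawed} if it has a cycle longer than $\ell_0$ with no marked piece, or if, after all pieces are removed, more than $\delta_0n/4$ of its edges lie in components with at least $k_0$ vertices. Use Lemma \ref{lem:arcs}, treating cycles longer than $\log^2n$ by part (i). The probability that $R-R_\ell\le B$ and $M_{\xi_i}(G)$ is flawed is at most
\[
\sum_{k>\ell_0}2Cke^{-\eps\delta k}+O(k_0e^{-\delta k_0})+o(1)\le\ell_0^{-3}+o(1).
\]

On $\mathcal E$ and given $\mathcal F$, the numbers of cycles of $M_i$ with exactly $1,\dots,\ell$ marked pieces are asymptotically independent Poisson variables with means $\frac12,\dots,\frac1{2\ell}$, as for any random pairing. They all vanish with probability at least $1/(2\ell_0)$, and then $M_i=M_{\xi_i}(G)$. Whether $M_i$ is flawed is determined by $\mathcal F$. Hence $\pr(\mathcal E,\ M_i\text{ flawed})\le2\ell_0^{-2}+o(1)$. So, except with probability $4\ell_0^{-2}+o(1)$, on $\mathcal E$ at least $n/2\ge m'$ of the $M_i$ are not flawed.

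\emph{Their pairings are nearly disjoint.} By Lemma \ref{lem:diverse}(ii), we may assume that $|M_i\setminus M_j|\ge\delta_0n$ for all $i\ne j$. Suppose that $M_i$ and $M_j$ are not flawed, and remove all pieces from both. At least $3\delta_0n/(4k_0)$ components of $M_i$ have fewer than $k_0$ vertices and are not components of $M_j$. Since $G$ has few short cycles, only $o(n)$ of them are cycles or join the same two ports as a component of $M_j$ with fewer than $k_0$ vertices. So the pairings of all $2m$ ports given by $M_i$ and $M_j$ differ in at least $dn$ pairs, where $d=\delta_0/(4k_0)$.

Consider any two fixed pairings of the $2m$ ports that differ in $dn$ pairs, and attach and mark the pieces at random. From an end of a marked piece, follow both pairings until they reach a marked piece. At each step they separate with probability at least $d-o(1)$, and stop with probability $\eps+o(1)$. Once separated, they stop at the same port with probability $o(1)$. So the induced pairings of the marked ports have at most $(\eps/d+o(1))\eps m$ common pairs in expectation. Changing a mark or transposing two attachments changes this number by $O(1)$. By Azuma's inequality it is at most $(4\eps/d)m'$ with probability $1-e^{-\Omega(n)}$.

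The packings $M_i$ depend on the marks and attachments, but only slightly. Indeed, $M_i$ is the $\xi_i$-best of all packings in $G-Y$, where $Y$ consists of the edges outside $M_i$ on cycles of length at most $\ell$. By (P1) there are $n^{O(\log n)}$ possibilities for $Y$. For each of them, the pairing of the $2m$ ports depends only on $\xi_i$ and the class of $G$. By the union bound, with high probability any two unflawed $M_i,M_j$ have
\[
|\alpha_i\cap\alpha_j|\le(4\eps/d)m'=O(\ell_0^{-1/4})m' .
\]

\emph{Conclusion.} The existence of $m'$ unflawed packings with these intersection bounds is determined by $\mathcal F$. When they exist and $\ell_0$ is large, Lemma \ref{lem:pairing} shows that with conditional probability at least $1-\tau/2$, one of them has all its marked pieces on a single cycle. This $M_i$ equals $M_{\xi_i}(G)$. As it is not flawed, its other cycles have length at most $\ell_0$.
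\end{proof}

We can now finish the proof of Theorem \ref{main}. First apply Lemma \ref{lem:merge} with $B=0$ and $\ell=2$, so that no cycle is forbidden. With probability at least $1-\tau-o(1)$, some maximum packing has at most one cycle longer than $\ell_0$. Then $R-\Lmax$ is at most the total length of the cycles of $G$ of length at most $\ell_0$, which has bounded expectation. This proves (ii).

Given $\tau$, use (ii) to choose $B$ with $\pr(R-\Lmax>B)\le\tau$, and apply Lemma \ref{lem:merge} again, now with $\ell=\ell_0$. By (P7) we have $\Lmax\le R_{\ell_0}$ with high probability. So with probability at least $1-2\tau-o(1)$, some $M_{\xi_i}(G)$ is a single cycle, and $\Lmax=R_{\ell_0}$. For $\ell(n)$ as in the theorem, $\Lmax\le R_{\ell(n)}\le R_{\ell_0}$ with high probability. Since $\tau$ is arbitrary, this proves (i).

For (iii), put $\ell=\log\log\log n$ and list the edges that lie on cycles of length at most $\ell$. Report failure if there are more than $\log n$ of them. Otherwise, for each subset $Y$ of these edges that meets all such cycles, and each $i\le n$, find the $\xi_i$-best packing of $G-Y$. This is a weighted perfect matching problem in $\Gamma(G-Y)$, with weights of $O(n^2)$ bits. The best result over all $Y$ is $M_{\xi_i}(G)$.

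If one of these $n$ packings is a single cycle, return it; otherwise report failure. A returned cycle has length $R_\ell(G)>\ell$, so it is a longest cycle. A cycle of linear length that is $\xi_i$-best for $\ell_0$ remains so for $\ell$. Hence the algorithm succeeds with high probability. \hfill$\square$

\section{Proof of Theorem \ref{cover}}\label{sec:cover}

Fix $\ell$, and call a subgraph \emph{admissible} if it has maximum degree at most $2$ and no cycle of length at most $\ell$. Let $H(G)$ be the admissible subgraph with the most edges, with ties broken lexicographically. With high probability $G$ has at least $e^{-c}n/2$ isolated vertices, and its cycles of length at most $\ell$ are vertex disjoint. Let $N_k$ be the number of $k$-cycles of $H(G)$ on this event, and $0$ otherwise.

Such a cycle $Z$ has an edge $ab$ that lies on no cycle of length at most $\ell$. Choose isolated vertices $a',b'$. Form $G'$ by deleting all edges at $a$ and $b$ except those of $Z-ab$, and adding $aa'$ and $bb'$. Every maximum admissible subgraph of $G'$ contains $aa'$ and $bb'$. Replacing these two edges by $ab$ gives an admissible subgraph of $G$, and this replacement preserves the order. Therefore
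\[
H(G')=H(G)-ab+aa'+bb',
\]
and $H(G')$ has a path component with $k+2$ vertices and ends $a',b'$.

There are $\Omega(n^2)$ choices of $a',b'$. Given $G'$ and this path, the graphs $G$ leading to it have total probability $O(n)$ times that of $G'$, since two edges are removed, one is added, and any further edges meet $a$ or $b$. So if $P_k$ is the number of path components of $H(G)$ with $k+2$ vertices, then $\E N_k=O(\E P_k/n)$, with a constant depending only on $c$. Since $\sum_kkP_k\le n$, we get $\sum_kk\,\E N_k=O(1)$.

Thus $H(G)$ contains a cycle with probability $O(1/\ell)+o(1)$. When it contains none, it is a largest union of disjoint paths. As $G$ is not Hamiltonian, we then have $\mu(G)=n-\nu_\ell(G)$, and $H(G)$ stays the same for every larger $\ell$. This proves the formula.

To find $H(G)$, take $\ell=\log\log\log n$. For each set $Y$ as in the previous algorithm, compute the best subgraph of $G-Y$ with maximum degree at most $2$, which is again a weighted matching problem \cite{LP}. Joining the paths of $H(G)$ in a cyclic order gives an optimal Hamilton completion. \hfill$\square$

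\end{document}
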